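# Higher rational connectedness and rational points over function fields

Claude

*Autonomous unpublished manuscript*

# 1. Résumé en français

Nous définissons, pour tout $n\ge1$, une notion de $(n-1)$-connexité rationnelle. Elle demande une application très libre de $\mathbb P^n$ vers la variété, ainsi que l'irréductibilité des familles de faces à bord fixé. Nous démontrons qu'une variété ayant cette propriété sur un corps de fonctions de dimension $n$ possède un point rationnel. Cela étend le théorème de Graber, Harris et Starr aux bases de dimension quelconque. Aucune hypothèse n'est faite sur les fibres singulières ni sur le rang de Picard.

# 2. Introduction

## 2.1 Motivation

A fibre bundle over a complex of dimension $n$ has a section if its fibre is $(n-1)$-connected. Rational connectedness and rational simple connectedness are the algebraic counterparts of this hypothesis for $n=1$ and $n=2$.

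Arsen Shebzukhov [Sh] showed that spaces of stable maps to a wonderful group compactification are usually reducible, but have one distinguished component. He suggested it as the canonical component needed to define rational simple connectedness. The main test of such a definition is whether it produces rational points. In this paper we give a definition by canonical components, for every $n$ and every Picard rank, and prove that it does.

## 2.2 Rational curves and rational points

Let $k$ be an algebraically closed field. A *function field of dimension $n$* is the function field of an $n$-dimensional variety over $k$.

**Theorem** (Tsen–Lang [La])**.** *A hypersurface of degree $d$ in $\mathbb P^N$ over a function field of dimension $n$ has a rational point if $d^n\le N$.*

Tom Graber, Joe Harris and Jason Starr found the geometry behind the case $n=1$.

**Theorem** ([GHS])**.** *In characteristic zero, a smooth projective rationally connected variety over a function field of dimension one has a rational point.*

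Johan de Jong, Xuhua He and Jason Starr treated surfaces.

**Theorem** ([dJHS, Corollary 1.1])**.** *In characteristic zero, let $\mathcal X\to S$ be a morphism of smooth projective varieties with $\dim S=2$. Suppose that, away from finitely many points of $S$, the fibres are irreducible and there is a relatively ample line bundle. If the geometric generic fibre is rationally simply connected by chains of free lines and has a very twisting surface, then there is a rational section.*

Yi Zhu [ZhY] adapted their method to homogeneous spaces of higher Picard rank. Recent work of Junhui Zhu [ZhJ] establishes strong rational simple connectedness for horospherical varieties of Picard rank one.

Harris [Ha] asked which geometric property should replace the inequality $d^n\le N$ for arbitrary $n$. The problem is stated again in the introduction of [A+]. We know of no earlier general criterion for $n\ge3$.

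## 2.3 Higher rational connectedness

Severi–Brauer varieties show that a line bundle must be part of the data. We therefore work with a *cone* $Y$, such as the punctured affine cone over a smooth projective variety, or a universal torsor.

A *$j$-simplex* is a map $\varphi:\mathbb A^{j+1}\setminus0\to Y$ given by homogeneous polynomials. The bundle $\varphi^*T_Y$ descends to a bundle $E_\varphi$ on $\mathbb P^j$. We call $\varphi$ *very free* if
$$H^i(\mathbb P^j,E_\varphi(-l))=0\qquad\text{for } i>0,\quad 0\le l\le j+1 .$$
For $j=1$ this says that $E_\varphi$ is ample. The *faces* of $\varphi$ are its restrictions to coordinate subspaces. Its *boundary* is the collection of its proper faces.

A cone over a field $K$ is *rationally $(n-1)$-connected* if it has a very free $n$-simplex over $\overline K$ with the following two properties. Here $W_j$ is the component of the space of very free $j$-simplices which contains its $j$-dimensional faces.

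- (a) The component $W_{n-1}$ is defined over $K$.
- (b) For $1\le j\le n-1$, the members of $W_j$ with a given general boundary form an irreducible family.

**Example 1.** Let $g:\mathbb P^1\to X\subset\mathbb P^N$ be a very free curve in characteristic zero. The bundle $E$ is the Atiyah extension of $g^*T_X$ by $\mathcal O$. The connecting map sends $dg\in H^0(g^*T_X(-2))$ to $\deg g\ne0$ in $H^1(\mathcal O(-2))$, so $E$ is ample. Thus the cone over a rationally connected variety is rationally $0$-connected.

**Example 2.** For $n=2$ we ask for a canonical component of rational curves whose members through two general points form an irreducible family, and for one very free plane with its lines in that component.

## 2.4 Existence of rational points

**Theorem A.** *Let $K$ be a function field of dimension $n\ge1$, of any characteristic. Let $Y$ be a rationally $(n-1)$-connected cone over $K$. Then every proper $K$-variety $X$ admitting a rational map $Y\dashrightarrow X$ has a $K$-point.*

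The hypothesis concerns only the generic fibre, so the degenerations are arbitrary. In higher Picard rank we obtain the following statement. Condition (a) can be read on $X$, as explained in Section 4.4.

**Theorem B.** *Let $K$ be a function field of dimension $n\ge1$ in characteristic zero. Let $X$ be a smooth projective geometrically integral $K$-variety with $\operatorname{Pic}(X_{\overline K})$ free of finite rank. Let $\eta$ be a Galois-invariant curve class which is positive on nonzero effective divisors. Suppose that the universal torsor of $X_{\overline K}$, graded by $\eta$, has a very free $n$-simplex satisfying* (a) *and* (b)*. Then $X(K)\ne\emptyset$ if and only if $X$ has a universal torsor over $K$, that is, if and only if the elementary obstruction vanishes.*

As in [GHS], we deform a multisection until a section splits off. Unlike [dJHS], we use no induction on the dimension of the base and prove no moduli space to be rationally connected. We attach cells to a multisection along $N$ divisors of the base and along their intersections. The resulting scheme moves in a family whose dimension grows like $N^n$. Very freeness removes the obstructions at the $n$-fold intersections. Everything else, including all degenerate fibres, contributes only $O(N^{n-1})$ obstructions. So the multisection must move.

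The comparison of parameters with obstructions goes back to Mori [Mo]. We also use an algebraic form of Milnor's join [Mi], Kollár's idea of smoothing conjugate pieces over a local field [Ko2], and a vanishing argument in the style of Arapura's Frobenius amplitude [Ar].

## 2.5 Hypersurfaces and Grassmannians

The definition matches the Tsen–Lang inequality asymptotically. It also applies beyond complete intersections.

**Theorem C.** *Assume that the characteristic is zero.*

1. *For $n\ge2$ there is a constant $c_n$ with the following property. Let $X\subset\mathbb P^N$ be a smooth hypersurface of degree $d\ge2$. Its cone is rationally $(n-1)$-connected if $N\ge c_nd^n$, or if $X$ is general and $N\ge d^n+c_nd^{\,n-1/n}$. It is not if $N<d^n$.*
2. *The Plücker cone of $\operatorname{Gr}(r,N)$ is rationally $1$-connected for $2\le r\le N-2$.*

The rational points in these examples are already known. The second example gives a short proof of de Jong's period–index theorem [dJ] in characteristic zero.

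We do not compare very free planes with very twisting surfaces, so we do not claim that Theorem A contains [dJHS]. We also leave open whether the hypothesis holds for all wonderful group compactifications when $n=2$, and whether it follows from the Chern character conditions of [A+].

# 3. Very free simplices

In this chapter $K$ is any field, and $K^s$ is its separable closure.

## 3.1 Definitions and preliminaries

**Definition 3.1.1.** Give the variables $y_1,\dots,y_p$ positive weights $a_i$, and let $F=(F_1,\dots,F_t)$ be homogeneous polynomials over $K$. A *cone* is a smooth, geometrically integral, $\mathbb G_m$-stable open subscheme $Y$ of $\{F=0\}$.

For a $K$-scheme $T$ with a line bundle $L$, a *map* $\varphi:(T,L)\to Y$ is a solution $y_i\in H^0(T,L^{a_i})$ of $F=0$ which takes values in $Y$ in local trivializations. We put
$$E_\varphi=\ker\Big(dF:\bigoplus L^{a_i}\to\bigoplus L^{\deg F_j}\Big).$$
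A *$j$-simplex of degree $e\geq1$* is a map $(\mathbb P^j,\mathcal O(e))\to Y$.

The sheaf $E_\varphi$ is a vector bundle, compatible with pullback. If $(T,L)$ is thickened by a square-zero ideal $\mathcal I$, the obstruction to extending $\varphi$ lies in $H^1(T,E_\varphi\otimes\mathcal I)$.

Fix $e$ and let $M_j$ be the scheme of very free $j$-simplices. Let $M_{\partial j}$ be the scheme of compatible families of very free simplices on the proper coordinate subspaces of $\mathbb P^j$. A compatible family on a union of coordinate subspaces is the same as a map from the reduced union, as one sees by comparing coefficients of monomials.

**Lemma 3.1.2.** *Faces of very free simplices are very free. The scheme $M_j$ and the morphism $\partial:M_j\to M_{\partial j}$ are smooth.*

**Proof.** The first assertion follows from the restriction sequence for a hyperplane. The obstructions for the other two lie in $H^1(E_\varphi)$ and $H^1(E_\varphi(-j-1))$. ∎

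Since $\mathrm{GL}_{n+1}$ is connected, all $j$-dimensional faces of a very free $n$-simplex lie in one component $W_j$ of $M_{j,\overline K}$. If $W_{n-1}$ is defined over $K$, so are the $W_j$ with $j<n$. Condition (b) means that the generic fibre of $W_j\to\partial(W_j)$ is geometrically irreducible.

Let $\mu_b$ be the map raising every homogeneous coordinate to the power $b$.

**Lemma 3.1.3.** *Let $\varphi$ be a very free $n$-simplex and $\mathcal G$ a coherent sheaf on $\mathbb P^n$. Then $H^i(\mathcal G\otimes\mu_b^*E_\varphi)=0$ for $i>0$ and $b\gg0$.*

**Proof.** For $1\le a\le b$, the bundle $\mu_{b*}\mathcal O(-a)$ is a sum of line bundles $\mathcal O(-l)$. There is one for each exponent vector $u$ with $0\le u_i<b$ and $|u|+a=lb$. Hence $1\le l\le n+1$, and the lemma holds for $\mathcal G=\mathcal O(-a)$. Any $\mathcal G$ is a quotient of a sum of such bundles. The result follows by descending induction on $i$. ∎

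## 3.2 Twisted joins

Let $K'/K$ be a finite Galois extension with group $\Gamma$. Take coordinates $z_{i\gamma}$, with $0\le i\le n$ and $\gamma\in\Gamma$. The equations
$$z_{i\gamma}z_{i\delta}=0\qquad(\gamma\ne\delta)$$
define a union of copies of $\mathbb P^n$, indexed by $\Gamma^{n+1}$. The semilinear action $\delta(z_{i\gamma})=z_{i,\delta\gamma}$ descends this union to a polarized $K$-scheme $J$. The maps $\mu_b$ descend too.

**Definition 3.2.1.** A *very free join* in $Y$ is a map $(J,\mathcal O(e))\to Y$ over $K$ which is very free on each component of $J_{K'}$.

**Proposition 3.2.2.** *A rationally $(n-1)$-connected cone contains a very free join, for some $K'$.*

**Proof.** For a nonempty proper subset $I\subset\{0,\dots,n\}$, write $W_I$ for the copy of $W_{|I|-1}$ attached to that coordinate subspace. For the full set, let $W_I$ consist of all very free $n$-simplices with faces in these components.

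Let $\mathcal S$ be a collection of nonempty subsets, closed under taking nonempty subsets. Let $W(\mathcal S)$ be the scheme of compatible families $(\varphi_I\in W_I)_{I\in\mathcal S}$. It is nonempty. If $I$ is maximal in $\mathcal S$, and $\partial I$ denotes the collection of its nonempty proper subsets, then
$$W(\mathcal S)=W(\mathcal S\setminus\{I\})\times_{W(\partial I)}W_I .$$
By Lemma 3.1.2, all restriction maps between these schemes are smooth.

Suppose that $\mathcal S$ contains only proper subsets. We claim that $W(\mathcal S)$ is geometrically irreducible. By induction this holds for $W(\mathcal S\setminus\{I\})$ and $W(\partial I)$, so the smooth map between them is dominant. By (b), or by the irreducibility of $Y$ if $|I|=1$, the smooth map $W(\mathcal S)\to W(\mathcal S\setminus\{I\})$ then has geometrically irreducible generic fibre. This proves the claim.

List all nonempty subsets as $I_1,\dots,I_s$, by increasing size, and put $V_i=W(\{I_1,\dots,I_i\})$. Let $O_s=V_s$. By descending induction choose a nonempty open $O_{i-1}\subset V_{i-1}$ in the image of $O_i$. For $i<s$ we also require the fibres of $V_i$ over $O_{i-1}$ to be geometrically irreducible.

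We construct finite Galois-stable sets $\Sigma_{I_i}\subset W_{I_i}(K^s)$ such that, for compatible families with members in these sets:

1. every family on $\partial I_i$ is the boundary of a member of $\Sigma_{I_i}$;
2. every family on $\{I_1,\dots,I_i\}$ lies in $O_i$.

Suppose this is done below $i$, and let $\beta$ be a family on $\partial I_i$. By (1) it extends to $\{I_1,\dots,I_{i-1}\}$. There are finitely many extensions, and they all lie in $O_{i-1}$. So the fibre of $W_{I_i}$ over $\beta$ is smooth and nonempty. If $i<s$, it is geometrically irreducible, and each extension defines a dense open subset of it on which the completed family lies in $O_i$. If $i=s$ there is no condition to impose. Choose a $K^s$-point of the fibre satisfying all these conditions. The Galois orbits of these points, as $\beta$ varies, form $\Sigma_{I_i}$.

Let $K'$ be a finite Galois extension over which all the chosen simplices are defined. The diagonal action of $\Gamma$ on $\Gamma^I$ is free. By (1) and induction on $|I|$, we can therefore choose equivariant maps $\Gamma^I\to\Sigma_I$ compatible with faces, one orbit at a time. They glue to an equivariant map from $J_{K'}$, which descends to $K$. ∎

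## 3.3 Maps from split schemes

Fix a very free join $\varphi$. Write $K'=K[x]/(f)$, with $f$ monic of degree $m$.

**Definition 3.3.1.** Let $P$ be a reduced $K$-scheme with a finite morphism $\tau=(\tau_0:\dots:\tau_n):P\to\mathbb P^n$. We call $P$ *split* if, for every $j$, the polynomial $f$ has a root in the ring of functions of
$$\{\tau_j\ne0,\ \tau_{j+1}=\dots=\tau_n=0\}_{\rm red}.$$
We put $\mathcal O_P(1)=\tau^*\mathcal O(1)$.

**Proposition 3.3.2.** *Let $P$ be split and let $\mathcal F$ be a coherent sheaf on $P$. For arbitrarily large $d$ there are a finite extension $L$ of $K(w)$ inside $K((w))$ and a map $\psi:(P_L,\mathcal O(d))\to Y$ with $H^1(P_L,E_\psi\otimes\mathcal F)=0$.*

**Proof.** We first degenerate $P$ to a scheme whose reduction maps to $J$.

Let $B_j$ be the ring of $\{\tau_j\ne0\}$. Since $f$ is separable, its roots lift through nilpotents. So there are $\zeta_j,b_{ij}\in B_j$ with
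$$f(\zeta_j)=\sum_{i>j}b_{ij}\,\tau_i/\tau_j .$$
Choose integers $0=c_0<\dots<c_n$ and put $\sigma_i=w^{-c_i}\tau_i$. Let $\mathcal P$ be the normalization of $\mathbb P^n_{K[w]_{(w)}}$ in $P_{K(w)}$, with respect to $\sigma$. Since $P_{K(w)}$ is reduced and the base is excellent, $\mathcal P$ is finite over this projective space. It is flat over $K[w]_{(w)}$, with generic fibre $P_{K(w)}$. The ample bundle $\mathcal L=\sigma^*\mathcal O(1)$ extends $\mathcal O_P(1)$.

Let $\mathcal B_j$ be the ring of $\{\sigma_j\neq0\}\subset\mathcal P$. It contains all $w^{c_j}\tau_i/\tau_j$. Each $b_{ij}$ is integral over the polynomial ring in the ratios $\tau_l/\tau_j$. Hence $w^{Cc_j}b_{ij}\in\mathcal B_j$ for a constant $C$ independent of the $c_i$.

Now choose $c_{j+1}>(C+1)c_j$. Since $\tau_i/\tau_j=w^{c_i-c_j}\sigma_i/\sigma_j$, we get $f(\zeta_j)\in w\mathcal B_j$. Thus $\zeta_j$ is integral and belongs to $\mathcal B_j$. It is a root of $f$ on the special fibre.

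Let $P_0$ be the reduced special fibre. Over $K'$, the root $\zeta_j$ gives orthogonal idempotents $\varepsilon_{j\gamma}$ on $\{\sigma_j\ne0\}\subset P_0$. Their sum is $1$, and $\delta(\varepsilon_{j\gamma})=\varepsilon_{j,\delta\gamma}$. For large $b_0$, the sections
$$z_{j\gamma}=\varepsilon_{j\gamma}\sigma_j^{b_0}$$
extend by zero to $P_{0,K'}$. They define a $K$-morphism $\pi:P_0\to J$. It is finite because $\pi^*\mathcal O(1)=\mathcal L^{b_0}$ is ample. Put
$$\psi_0=\varphi\circ\mu_b\circ\pi,\qquad d=b_0be .$$

Extend $\mathcal F$ to a coherent sheaf on $\mathcal P$ which is flat over the base. Filter its special fibre, and that of $\mathcal O_{\mathcal P}$, by powers of the nilradical. This gives finitely many sheaves $\mathcal G$ on $P_0$. Over $K'$, each $\pi_*\mathcal G$ has a filtration by sheaves on the components of $J$. By Lemma 3.1.3, all $H^1(E_{\psi_0}\otimes\mathcal G)$ vanish for $b\gg0$.

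Therefore $\psi_0$ extends successively to all infinitesimal neighbourhoods of $P_0$ in $\mathcal P$. By the theorem on formal functions it extends over $K[[w]]$. The extension takes values in $Y$ by properness. By semicontinuity, $H^1(E\otimes(\mathcal O\oplus\mathcal F))=0$ on the generic fibre.

The maps $(P,\mathcal O(d))\to Y$ with this vanishing form a smooth $K$-scheme, and we have found a $K((w))$-point of it. Choose étale coordinates there and approximate their values by elements of $K(w)$. Hensel's lemma gives a $K((w))$-point which is algebraic over $K(w)$. ∎

# 4. Rational points over function fields

In this chapter $K$ is a function field of dimension $n\geq 1$, the cone $Y$ contains a very free join, and $Y\dashrightarrow X$ is a rational map to a proper variety. We keep the notation $K',\Gamma,f,m$. If $m=1$, then $Y(K)\neq\emptyset$, so we assume $m\ge2$.

## 4.1 The cells

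Put $\nu=(2n+1)\,n!$. For $N>n$, take variables $\rho_0$ and $\rho_{\alpha\gamma}$, with $1\le\alpha\le N$ and $\gamma\in\Gamma$. Let $\mathfrak j$ be the radical monomial ideal generated by
$$\rho_{\alpha\gamma}\rho_{\alpha\delta}\quad(\gamma\ne\delta),\qquad \rho_{\alpha_0\gamma_0}\cdots\rho_{\alpha_n\gamma_n}\quad(\alpha_0<\dots<\alpha_n).\tag{1}$$
For a word $\boldsymbol\gamma=(\gamma_1,\dots,\gamma_j)$ of length $1\le j\le n$, put
$$U_{\boldsymbol\gamma}=\sum_{\alpha_1<\dots<\alpha_j}(\rho_{\alpha_1\gamma_1}\cdots\rho_{\alpha_j\gamma_j})^{\nu/j},\qquad U_0=\rho_0^\nu .$$

The zero set of $\mathfrak j$ is the union of the coordinate subspaces with coordinates $\rho_0,\rho_{\alpha_1\gamma_1},\dots,\rho_{\alpha_j\gamma_j}$, where $\alpha_1<\dots<\alpha_j$ and $0\le j\le n$. On this set we have:

> (∗) If exactly $i\ge1$ of the $\rho_{\alpha\gamma}$ are nonzero, then exactly one $U_{\boldsymbol\gamma}$ of length $i$ is nonzero, and all longer ones vanish.

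So the $U$ define, on each such subspace, a finite morphism $\iota_{\boldsymbol\gamma}$ from $\mathbb P^j$ to the projective space with coordinates $u_0,u_{\boldsymbol\gamma}$. It depends only on the word $(\gamma_1,\dots,\gamma_j)$. Let $P^\flat$ be the reduced union of the images. It does not depend on $N$.

Add a coordinate $x$, and define $P$ by the ideal of $P^\flat$ and the equation
$$u_0^m f(x/u_0)=\lambda x^{m-1},\qquad \lambda=\sum_{\gamma\in\Gamma}u_\gamma .\tag{2}$$
The group $\Gamma$ acts on words letter by letter. We use this action to descend $P$ from $K'$ to $K$.

**Lemma 4.1.1.** *The homogeneous coordinate ring just defined is reduced. The scheme $P$ is split by $\tau_0=u_0$ and $\tau_j=\sum_{|\boldsymbol\gamma|=j}u_{\boldsymbol\gamma}$.*

**Proof.** Equation (2) is monic in $x$, so the ring is free over that of $P^\flat$. Every component of $P^\flat$ contains $(1:0:\dots:0)$, where (2) becomes $f(x)=0$. So the extension is generically étale, and the ring is reduced.

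By (∗), the $\tau_j$ have no common zero on $P$, so $\tau$ is finite. The stratum with $j=0$ in Definition 3.3.1 is $\operatorname{Spec}K'$. On the stratum with $j\ge1$, exactly one $u_{\boldsymbol\gamma}$ of length $j$ is nonzero at each point. Its first letter is a locally constant equivariant function to $\Gamma$. This gives a $K$-morphism to $\operatorname{Spec}K'$. ∎

For a word of length $0\le j\le n$, define the *cell* $P_{\boldsymbol\gamma}=\mathbb P^j\times_{P^\flat}P$ over $K'$. We equip it with the pullback of $\mathcal O_{\mathbb P^j}(1)$. Apply Proposition 3.3.2 to the sum of the direct images of the sheaves $\mathcal O_{P_{\boldsymbol\gamma}}(-j-2n)$. We get a map $\psi:(P_L,\mathcal O(d))\to Y$ with
$$H^1\big(P_{\boldsymbol\gamma},E_\psi(-|\boldsymbol\gamma|-2n)\big)=0\quad\text{for all }\boldsymbol\gamma.\tag{3}$$

We may assume that $\psi$ is defined over $K$. Indeed, the field $K((w))\otimes_{k((w))}\overline{k((w))}$ is a union of Laurent series fields over $K$. It contains $K_1=L\cdot\overline{k(w)}$, a function field of dimension $n$ over $\overline{k(w)}$. So $K_1$ has a valuation which is trivial on $K$ and has residue field $K$. Hence $f$ stays irreducible over $K_1$, and $X(K_1)\ne\emptyset$ implies $X(K)\ne\emptyset$. We replace $K$ by $K_1$ and $k$ by $\overline{k(w)}$.

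Taking $d$ large, we may represent $\psi$ by $\Gamma$-invariant forms $\Phi_i\in K'[u,x]$ of degrees $da_i$.

## 4.2 A family of covers

Let $S$ be a normal projective model of $K$, and let $S'$ be its normalization in $K'$. Choose an effective ample Cartier divisor $B$ on $S$ whose pullback to $S'$ is very ample. Write $S^\circ$ and $S'^\circ$ for the complements of $B$. We take $B$ so large that:

- $S'^\circ\to S^\circ$ is étale, and the coefficients of $f$, $F$ and $\Phi$ are regular there;
- $F(\Phi)$ lies in the ideal generated over $\mathcal O(S'^\circ)$ by (2) and the ideal of $P^\flat$;
- $Y$ extends to a $\mathbb G_m$-stable open $\mathcal Y\subset\{F=0\}$ which is smooth over $S^\circ$;
- over every point of $S'^\circ$, the forms $\Phi$ map $P$ into $\mathcal Y$ and (3) holds.

Let $R$ be a homogeneous matrix whose rows generate the relations among the $F_j$ over $\mathcal O(S^\circ)[y]$. Thus $RF=0$. All these data are fixed before $N$ is chosen.

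Let $s_1,s_2,\dots$ be independent generic elements of $H^0(S',\mathcal O(B))$. We extend the ground field to the algebraic closure $k'$ of the field generated by their coefficients. This is harmless, because a $k'(S)$-point of $X$ specializes to a $k(S)$-point. Put
$$H=mB,\qquad q_\alpha=\prod_{\gamma\in\Gamma}\gamma(s_\alpha)\in H^0(S,\mathcal O(H)),\qquad Q=q_1\cdots q_N .$$

For $I\subset\{1,\dots,N\}$, let $D_I$ be the zero scheme of the $q_\alpha$ with $\alpha\in I$. In particular $D_\emptyset=S$. Call a point of $D_I$ *bad* if it lies on $B$, or if for some $\alpha\in I$ two of the $\gamma(s_\alpha)$ vanish at one point above it.

**Lemma 4.2.1.** *Along $D_I$, the $q_\alpha$ with $\alpha\in I$ form a regular sequence. The scheme $D_I$ is empty for $|I|>n$. For $|I|\le n$, its bad points form a closed subset of dimension less than $n-|I|$.*

**Proof.** A generic $q_\alpha$ vanishes on no subvariety defined over the algebraic closure of the field of the other sections. This gives the first two assertions and the bound for $D_I\cap B$.

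For $t\in S'^\circ$ and $\delta\ne1$, vanishing at $t$ and at $\delta t$ imposes two independent conditions on a section. So the locus in $S'^\circ$ where two conjugates of $s_\alpha$ vanish has dimension at most $n-2$. We cut it by the other $|I|-1$ divisors. ∎

Let $\mathcal V\subset S\times\mathbb P^N$, with coordinates $r_0,\dots,r_N$, be defined by
$$q_1r_1=q_2r_2=\dots=q_Nr_N .$$
Write $\mathcal O(l,D)=\mathcal O_{\mathbb P^N}(l)\otimes\mathcal O_S(D)$. The common value $v=q_\alpha r_\alpha$ is a section of $\mathcal O(1,H)$.

**Lemma 4.2.2.** *The sections $v$ and $q_\alpha$ are nonzerodivisors on $\mathcal V$. There is a section $a$ of $\mathcal O(n,(n-N)H)$ with $Qa=v^n$.*

**Proof.** Work at a point of $S$ where exactly the $q_\alpha$ with $\alpha\in I$ vanish. Since $|I|\le n<N$, the homogeneous coordinate ring of $\mathcal V$ there is
$$\mathcal O_S[r_0,(r_\alpha)_{\alpha\in I},v]/(q_\alpha r_\alpha-v)_{\alpha\in I}.$$
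The $q_\alpha$ and $r_\alpha$ together form a regular sequence, hence so do the products $q_\alpha r_\alpha$. Thus $v$ followed by the $q_\alpha r_\alpha-v$ is a regular sequence. Its terms are homogeneous of positive degree, so we may permute them. This shows that $v$ is a nonzerodivisor on $\mathcal V$, and so is its factor $q_\alpha$. Finally,
$$v^n=v^{n-|I|}\prod_{\alpha\in I}q_\alpha r_\alpha$$
is locally divisible by $Q$. ∎

We now substitute
$$\rho_0=r_0,\qquad \rho_{\alpha\gamma}=\frac{q_\alpha}{\gamma(s_\alpha)}\,r_\alpha,\qquad u=U(\rho).$$
These are sections on $\mathcal V\times_SS'$, with poles along $B$ bounded independently of $N$. The coefficients of (2) are $\Gamma$-invariant. So (2) defines a finite locally free cover $\mathcal V'\to\mathcal V$, on which $x$ is a section of $\mathcal O(\nu,cB)$ for a fixed $c$. The expressions
$$\tilde y=\Phi(U(\rho),x)$$
are invariant as well, and so are defined on $\mathcal V'$.

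Consider the following bundles on $\mathcal V'$, where $\deg R_l$ is the degree of the $l$-th relation:
$$C^0=\bigoplus_i\mathcal O(d\nu a_i,c_0B),\qquad C^1=\bigoplus_j\mathcal O(d\nu\deg F_j,c_1B),\qquad C^2=\bigoplus_l\mathcal O(d\nu\deg R_l,c_2B).$$
We choose $c_0\ll c_1\ll c_2$, independently of $N$. Then $\tilde y$ is a section of $C^0$, the equations give a polynomial map $F:C^0\to C^1$, and $R(y)$ maps $C^1$ to $C^2$ for $y\in C^0$.

**Lemma 4.2.3.** *For $c_1$ large, independently of $N$, the section $F(\tilde y)$ of $C^1$ is divisible by $v^{2n+1}$.*

**Proof.** Each generator in (1) becomes locally divisible by $v$. For the first type,
$$\rho_{\alpha\gamma}\rho_{\alpha\delta}=v\,r_\alpha\,\frac{q_\alpha}{\gamma(s_\alpha)\delta(s_\alpha)} .$$
For the second type, one of any $n+1$ sections $q_\alpha$ is locally invertible, and then $r_\alpha=v/q_\alpha$.

A form over $k$ vanishing on $P^\flat$ pulls back to an element of $\mathfrak j$. All exponents in this pullback are multiples of $2n+1$. So each of its monomials is divisible by the $(2n+1)$-st power of a generator.

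The coefficients expressing $F(\Phi)$ through such forms and (2) are fixed. This proves the divisibility after base change to $S'$, with bounded poles. Over the affine scheme $S^\circ$, the inclusion $\mathcal O_S\subset\mathcal O_{S'}$ has a linear retraction, and its poles along $B$ are fixed. Applying it gives the result. ∎

Let $G=H^0(S,\mathcal O((N+1)H))$. For $g\in G$, put
$$T_g=\{Qv=g\,r_0\}\subset\mathcal V'.$$
By Lemma 4.2.2, this projective family is flat over a neighbourhood $G^\circ$ of $0$.

We look for solutions of $F=0$ on $T_g$ of the form $y=\tilde y+a^2\xi$. Put
$$\mathcal A=\mathcal O(-2n,\,2(N-n)H),\qquad \Psi(\xi)=a^{-2}F(\tilde y+a^2\xi).$$
The factor $a^2$ makes the unknown $\xi$ very positive along $S$, at a fixed cost along the cells.

Since $v^{2n+1}=a^2Q^2v$, Lemma 4.2.3 and Taylor expansion show that $\Psi$ is a polynomial map $C^0\otimes\mathcal A\to C^1\otimes\mathcal A$ on $\mathcal V'$. It satisfies
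$$\Psi(0)|_{T_0}=0,\qquad d\Psi(0)=dF(\tilde y),\qquad R(\tilde y+a^2\xi)\,\Psi(\xi)=0.\tag{4}$$
The last identity holds because $a$ is a nonzerodivisor.

## 4.3 The obstruction space

On $T_0$ we have $F(\tilde y)=0$. Differentiating $RF=0$ shows that
$$C^\bullet:\qquad C^0\xrightarrow{\,dF(\tilde y)\,}C^1\xrightarrow{\,R(\tilde y)\,}C^2$$
is a complex of vector bundles on $T_0$, in degrees $0,1,2$.

For $|I|\le n$, let $\Pi_I\subset\mathbb P^N$ be the subspace with coordinates $r_0$ and $(r_\alpha)_{\alpha\in I}$. Let $Z_I\subset T_0$ be the inverse image of $D_I\times\Pi_I$.

**Lemma 4.3.1.** *The sheaf $\mathcal O_{T_0}$ has a filtration with quotients $\mathcal O_{Z_I}(-|I|,-bH)$, where $0\le b\le N$. Each $I$ occurs at most $n+1$ times.*

**Proof.** By flatness we may work on $\mathcal V$. Filter $\mathcal O/(Qv)$ by the ideals $(vq_1\cdots q_\alpha)$. The quotients are $\mathcal O/(v)$ and the sheaves $(\mathcal O/(q_\alpha))(-1,-\alpha H)$.

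The graded ring of $\mathcal O/(v)$ is $\mathcal O_S[r]/(q_\beta r_\beta)_\beta$. Filter it by the number of distinct variables among $r_1,\dots,r_N$ occurring in a monomial. The quotients are sums of the modules
$$\Big(\prod_{\beta\in I}r_\beta\Big)\,\mathcal O_{D_I}[r_0,(r_\beta)_{\beta\in I}].$$

The graded ring of $\mathcal O/(q_\alpha)$ is $\mathcal O_{D_{\{\alpha\}}}[r]/(q_\beta r_\beta)_{\beta\ne\alpha}$. Filter it in the same way, without counting $r_\alpha$. We get one quotient for each $I\ni\alpha$, with a generator of degree $|I|-1$. ∎

**Proposition 4.3.2.** *As $N\to\infty$,*
$$\dim\mathbb H^1(T_0,C^\bullet\otimes\mathcal A)=O(N^{n-1}).$$

**Proof.** By Lemma 4.3.1, it suffices to bound the groups
$$\mathbb H^1\big(Z_I,\ C^\bullet(-|I|-2n,\ bH)\big),\qquad N-2n\le b\le2N.\tag{5}$$
Let $\pi:Z_I\to D_I$ be the projection, and put
$$\mathcal R_I=R^1\pi_*\big(C^\bullet|_{Z_I}(-|I|-2n,0)\big).$$
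We claim that $\mathcal R_I$ is supported on the bad points.

Let $t\in D_I$ be a closed point which is not bad, and let $t'\in S'^\circ$ lie above it. For each $\alpha\in I$, exactly one conjugate $\gamma_\alpha(s_\alpha)$ vanishes at $t'$. So $\rho_{\alpha\gamma_\alpha}$ is a nonzero multiple of $r_\alpha$, and all other $\rho_{\beta\gamma}$ vanish on $\Pi_I$. After rescaling coordinates, $\pi^{-1}(t)$ is therefore the cell of the word $(\gamma_\alpha)_{\alpha\in I}$ over $t'$, and $\tilde y$ restricts to $\psi$.

In particular, away from bad points, $\tilde y$ takes values in $\mathcal Y$. On $\mathcal Y$, the transpose of $R$ presents the conormal bundle, which is locally free, and $dF$ maps onto the normal bundle. So the complex formed by $dF$ and $R$ is locally split exact in degree one, and it stays so after pullback. Its cohomology in degree zero is a vector bundle restricting to $E_\psi$ on the fibres. The claim now follows from (3) and cohomology and base change.

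For $b\gg0$, Serre vanishing and the Leray spectral sequence identify (5) with $H^0(D_I,\mathcal R_I(bH))$. By Lemma 4.2.1, this space is zero if $|I|=n$. It has dimension $O(b^{\,n-|I|-1})$ if $|I|<n$.

These estimates are uniform. The scheme $Z_I$ and the restricted complex depend only on the ordered tuple $(s_\alpha)_{\alpha\in I}$, and not on $N$. Any two tuples of the same length are conjugate under $\operatorname{Aut}(k'/k)$. So there is only one case for each value of $|I|$.

Summing over $I$ gives the bound
$$\sum_{j=0}^{n-1}(n+1)\binom Nj\,O(N^{n-j-1})=O(N^{n-1}).\qquad\blacksquare$$

## 4.4 Splitting off a section

Let $\mathcal M$ be the scheme of pairs $(g,\xi)$ with
$$g\in G^\circ,\qquad \xi\in H^0(T_g,C^0\otimes\mathcal A),\qquad \Psi(\xi)=0.$$
It is of finite type, since the family $T_g$ is flat and projective. By (4) it contains the point $0=(0,0)$.

**Lemma 4.4.1.** *For large $N$ there are a smooth connected curve $\Omega$, a point $o\in\Omega$, and a morphism $\Omega\to\mathcal M$ sending $o$ to $0$, along which $g$ is not constant.*

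**Proof.** The group $\mathbb H^1=\mathbb H^1(T_0,C^\bullet\otimes\mathcal A)$ is an obstruction space for $\mathcal M\to G$ at $0$. Indeed, take a small extension of Artin local rings over $\mathcal O_{G,0}$, with kernel $\mathfrak i$, and a solution over the smaller ring. Lift it to sections $\xi_i$ on an affine cover. By flatness and (4), the pair
$$\big(\xi_i-\xi_j,\ \Psi(\xi_i)\big)$$
is a Čech hypercocycle of degree one for $C^\bullet\otimes\mathcal A\otimes\mathfrak i$. Its class is functorial, and it vanishes exactly when the solution lifts.

We recall the resulting dimension estimate (compare [Ko1, I.2]). Write
$$\widehat{\mathcal O}_{\mathcal M,0}=A/\mathfrak a,\qquad A=\widehat{\mathcal O}_{G,0}[[z_1,\dots,z_h]],$$
with $h$ minimal. Let $\mathfrak m$ be the maximal ideal of $A$. For large $l$, the obstruction to lifting from $A/(\mathfrak a+\mathfrak m^l)$ to $A/(\mathfrak{ma}+\mathfrak m^l)$ lies in $\mathbb H^1\otimes\mathfrak a/\mathfrak{ma}$.

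No nonzero linear form on $\mathfrak a/\mathfrak{ma}$ kills this class. Otherwise the solution would lift to a strictly longer quotient of $A/\mathfrak m^l$. By minimality of $h$, the ring $A/(\mathfrak a+\mathfrak m^l)$ would surject onto that quotient, which is impossible. So $\mathfrak a$ has at most $\dim\mathbb H^1$ generators, and
$$\dim_0\mathcal M\ \ge\ h+\dim G-\dim\mathbb H^1 .$$

Since $H$ is ample, $\dim G$ grows like a positive multiple of $N^n$. By Proposition 4.3.2, $\dim_0\mathcal M>h$ for large $N$. The fibre over $g=0$ has dimension at most $h$ at $0$. Hence some irreducible curve through $0$ is not contained in that fibre. We take its normalization. ∎

**Theorem 4.4.2.** *Let $K$ be a function field of dimension $n$, and let $Y$ be a cone containing a very free join of dimension $n$. Every proper $K$-variety $X$ with a rational map $Y\dashrightarrow X$ has a $K$-point.*

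**Proof.** Take $\Omega$ as in Lemma 4.4.1, and let $S_Q=\{Q\neq0\}\subset S^\circ$. Over $S_Q\times\Omega$, the formulas
$$r_0=1,\qquad r_\alpha=\frac{g}{Qq_\alpha}$$
define a section of $\{Qv=gr_0\}\subset\mathcal V\times\Omega$. Its inverse image in $\mathcal V'\times\Omega$ is the finite cover
$$f(x)=\lambda x^{m-1},\qquad \lambda=\kappa\,g^\nu,\qquad \kappa=Q^{-\nu}\sum_{\alpha,\gamma}\gamma(s_\alpha)^{-\nu}\in k'(S).\tag{6}$$
We have $\kappa\ne0$. Indeed, by Lemma 4.2.1, exactly one term of the sum has a pole along a given component of $\{s_1=0\}$.

On the cover (6), the section $y=\tilde y+a^2\xi$ satisfies $F(y)=0$. Over $o$ we have $g=0$ and $\xi=0$, so there $y$ is the restriction of $\psi$ to the cell of the empty word. Thus $y$ takes values in $\mathcal Y$ over $S_Q\times\{o\}$. Since the cover is finite and $\mathcal Y$ is open, the same holds over the generic point of $S_Q\times\Omega$.

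The nonconstant map $g:\Omega\to G$ has a pole at some point $\infty$ of the smooth completion of $\Omega$. Complete the field $k'(S\times\Omega)$ along $S\times\{\infty\}$. This gives a field $k'(S)((\varpi))$ in which $\lambda$ has negative valuation. Put $x=\lambda z$ in (6) and divide by $\lambda^m$. The equation reduces to
$$z^m-z^{m-1}=0,$$
which has the simple root $z=1$. By Hensel's lemma, (6) has a root in $k'(S)((\varpi))$.

So the smooth variety $Y$ has a point over this field. By the Lang–Nishimura lemma, so does $X$. Properness gives a $k'(S)$-point of $X$. The specializations described in Sections 4.1 and 4.2 give a point over the original field. ∎

**Proof of Theorem A.** Combine Proposition 3.2.2 and Theorem 4.4.2. ∎

**Proof of Theorem B.** Let $\mathbb T$ be the torus with character group $\operatorname{Pic}(X_{\overline K})$. The class $\eta$ is a cocharacter of $\mathbb T$ defined over $K$. A simplex of degree $e$ in the universal torsor consists of a morphism $\mathbb P^j\to X$ with lines of class $e\eta$ and an isomorphism of $\mathbb T$-torsors on $\mathbb P^j$. Thus $M_j$ is a $\mathbb T$-torsor over an open subscheme of $\operatorname{Hom}(\mathbb P^j,X)$, and the two schemes have the same components. Condition (a) means that the corresponding component for $X$ is Galois-stable.

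If $X(K)\ne\emptyset$, a universal torsor exists over $K$ [CTS, §2.2]. Conversely, let $Y$ be such a torsor. An ample bundle on $X_{\overline K}$ pulls back to a trivial ample bundle on $Y_{\overline K}$, so $Y$ is quasi-affine. The ring of functions of $Y_{\overline K}$ is $\bigoplus_LH^0(X_{\overline K},L)$, and $\eta$ grades it positively. So $Y$ is open in the spectrum of a finitely generated positively graded $K$-algebra. It is therefore a rationally $(n-1)$-connected cone, and Theorem A applies. ∎

# 5. Examples

We assume that the characteristic is zero and prove Theorem C. The computations are made over an algebraically closed field. In each case $M_{n-1}$ turns out to be irreducible, so (a) holds over every field of definition.

## 5.1 Hypersurfaces

Let $X=\{F=0\}\subset\mathbb P^N$ be smooth of degree $d\ge2$. Put $h(l)=\binom{l+n}{n}$. For an $n$-simplex of degree $e$, the bundle $E_\varphi$ is the kernel of the surjection $\mathcal O(e)^{N+1}\to\mathcal O(de)$. So, for $e>n$, the simplex is very free exactly when the forms $\partial_iF(\varphi)$ generate all forms of degree $de-n-1$.

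The next argument uses the singular locus of a system of forms, as in Birch [Bi].

**Lemma 5.1.1.** *Suppose that $j\ge1$ and $N\ge4\binom{de+j}{j}$. If $M_j$ is nonempty, it is irreducible, and the generic fibre of $\partial$ is geometrically irreducible.*

**Proof.** It suffices to show that $M_j\times_{M_{\partial j}}M_j$ is irreducible. Let $V$ be the space of pairs of degree $e$ forms on $\mathbb P^j$ which agree on the boundary. The fibre product is open in
$$Z=\{\varphi\in V^{N+1}:F(\varphi)=0\}.$$
The map $\varphi\mapsto F(\varphi)$ takes values in the span of the powers $s^d$ with $s\in V$. This span has dimension $c\le2\binom{de+j}{j}$.

Let $\ell$ be a nonzero linear form on the span, and choose $s$ with $\ell(s^d)\ne0$. On the subspace $\{ys:y\in\mathbb A^{N+1}\}$, the form $\ell(F(\varphi))$ equals $\ell(s^d)F(y)$, which is nonsingular. So its critical cone meets this subspace only at zero, and has codimension at least $N+1$.

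As $\ell$ varies, the union of these cones has codimension at least $N+2-c\ge c+2$. Hence $Z$ is a complete intersection which is regular in codimension one, so it is normal. Being a cone, it is connected. Therefore it is irreducible. ∎

**Proof of Theorem C(1).** *Every smooth hypersurface.* Take $e=n+1$. Let $\ell$ be a nonzero linear form on forms of degree $(d-1)e$. Restricting to $\{ys\}$ with $\ell(s^{d-1})\ne0$ shows that the cone
$$\{\varphi:\ell(\partial_iF(\varphi))=0\text{ for all }i\}$$
has codimension at least $N+1$. If $N\ge2h(de)$, the union of these cones has codimension greater than $h(de)$. It then cannot contain $\{F(\varphi)=0\}$.

So for some solution $\varphi$, the $\partial_iF(\varphi)$ span all forms of degree $(d-1)e=de-n-1$. This solution has no base point and is very free. Together with Lemma 5.1.1, this proves the assertion for $N\ge c_nd^n$.

*The general hypersurface.* We use Nenashev's theorem [Ne, Theorem 1]. It says that, for $a,l\ge1$, general forms $g_1,\dots,g_z$ of degree $a$ in $n+1$ variables generate all forms of degree $a+l$ whenever
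$$z\ge \frac{h(a+l)}{h(l)}+h(l).$$
Take $e=n+2+\lfloor d^{1/n}\rfloor$, $a=(d-1)e$ and $l=e-n-1$. Then
$$\frac{h(de-n-1)}{h(e-n-1)}=\prod_{i=1}^n\frac{de-i}{e-i}=d^n+O(d^{\,n-1/n}).\tag{7}$$
Both $h(e)$ and $\binom{de+n-1}{n-1}$ are $O(d^{\,n-1/n})$. So, in the stated range, Nenashev's inequality holds for $z=N+1-h(e)$, and Lemma 5.1.1 applies for $j<n$.

As in [St], start from a hypersurface containing the span of a Veronese variety. Let the first $h(e)$ coordinates of $\varphi$ be the monomials of degree $e$, and let the remaining coordinates $y_1,\dots,y_z$ be zero. Put $F_0=\sum y_iG_i$, where $G_i$ is a form of degree $d-1$ in the first $h(e)$ variables with $G_i(\varphi)=g_i$.

The forms $\partial_iF_0(\varphi)$ generate everything in degree $de-n-1$, and hence in degree $de$. So the scheme of pairs $(F,\varphi)$ with $F(\varphi)=0$ is smooth over the space of forms $F$ at $(F_0,\varphi)$. Having no base point and generating in degree $de-n-1$ are open conditions. Thus a general hypersurface has a very free $n$-simplex of degree $e$.

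*The lower bound.* Suppose that $X$ has a very free $n$-simplex. By Lemma 3.1.3, we may compose it with $\mu_b$ and assume $e>n$. Generation in degree $de-n-1$ forces $N+1$ to be at least the product in (7). Each factor exceeds $d$, so $N\ge d^n$. ∎

## 5.2 Grassmannians

**Proof of Theorem C(2).** A map from $(T,L)$ to the Plücker cone is a rank $r$ quotient $\mathcal O^N\to V$ with an isomorphism $\det V\simeq L$. There is an exact sequence
$$0\to\mathfrak{sl}(V)\to V^{N}\to E\to0 .$$

Take a stable bundle $V$ of rank $r$ on $\mathbb P^2$; such bundles exist in every rank [DLP]. Twist it so that it is ample and globally generated, and so that $V(-l)$ has no higher cohomology for $0\le l\le3$. Since $N\ge r+2$, it is generated by $N$ sections. For these values of $l$ we have $H^2(E(-l))=0$, and
$$H^1(E(-l))\simeq H^2(\mathfrak{sl}(V)(-l))\simeq H^0(\mathfrak{sl}(V)(l-3))^\vee=0,$$
because $V$ is simple. So we have a very free plane, of degree $e=c_1(V)\ge r$.

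The space of degree $e$ maps from $\mathbb P^1$ to the Grassmannian is irreducible [Th], hence so is $M_1$. On a dense open subset of $M_1$, the quotient bundle is the balanced bundle $V_0$ of degree $e$, which is ample.

Fix two endpoints and represent them by $r\times N$ matrices. To give a member of this open subset with those endpoints, we choose:

- an isomorphism $\det V_0\simeq\mathcal O(e)$;
- frames of $V_0$ at $0$ and $\infty$, compatible with this isomorphism;
- $N$ generating sections with the prescribed values in these frames.

Since $H^1(V_0(-2))=0$, these choices form an open subset of an affine bundle over an irreducible variety. So the general fibre of $\partial$ is irreducible. ∎

**Corollary 5.2.1** (de Jong [dJ])**.** *Over a function field of dimension two in characteristic zero, the period of a central simple algebra equals its index.*

**Proof.** Let $A$ have period $r\ge2$. After passing to a matrix algebra, we may assume that its degree $N$ is at least $r+2$. The variety of right ideals of reduced dimension $r$ is a form of $\operatorname{Gr}(r,N)$. Its Plücker bundle is defined over $K$, because the obstruction is $r[A]=0$. By Theorems A and C it has a rational point, so the index divides $r$. The period always divides the index. ∎
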